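\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\down}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\up}[1]{\left\lceil #1\right\rceil}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Te}{\mathcal{T}_3^{\mathrm{exc}}}
\newcommand{\qq}{\sim_{\QQ}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

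\title{Threefold log canonical thresholds in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The log canonical thresholds of all three-dimensional excellent
singularities, of equal or mixed characteristic and with arbitrary
residue fields, accumulate exactly at the complex two-dimensional
thresholds other than $1$. Over an algebraically closed field of
characteristic different from $2$ and $3$, the set of three-dimensional
thresholds is the same as over $\CC$.
\end{abstract}
\maketitle

\section{Introduction}
Consider a normal scheme $X$ with log canonical singularities and an
effective $\QQ$-Cartier Weil divisor $F\ne0$ on it. The \emph{log canonical
threshold} $c(X,F)$ is the largest $c$ for which $(X,cF)$ is log canonical.
For an algebraically closed field $\kk$, let $\T_d(\kk)$ be the set of
thresholds on $d$-dimensional $\kk$-varieties, and put $\T_d:=\T_d(\CC)$.
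All the sets $\T_3(\kk)$ are contained in
\[
\Te:=\left\{c(X,F)\ \left|\
\text{\begin{tabular}{p{230pt}}
$X$ is the spectrum of a three-dimensional excellent local ring
with a dualizing complex
\end{tabular}}\right.\right\}.
\]
Here the characteristic may be mixed and the residue field may be
imperfect. We write $\partial\T$ for the set of accumulation points of $\T$.

Koll\'ar \cite[8.21]{Ko2} conjectured that thresholds accumulate only to
thresholds of smaller dimension. Prokhorov \cite{P} proved this for
$\T_3\cap[\frac12,1]$. The equality $\partial\T_d=\T_{d-1}\setminus\{1\}$
was then obtained by McKernan and Prokhorov \cite{MP} for $d=3$, and by
Hacon, McKernan and Xu \cite{HMX} for all $d$. Liu, Meng and Xie
\cite{LMX} described how thresholds approach an accumulation point of the
first order. All of this is in characteristic zero. For threefolds of
residue characteristic $p>5$, the ascending chain condition (ACC) is known
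by work of Birkar \cite{Bi} and Waldron \cite{W}.

Our main theorem removes every assumption on the characteristic and on
the residue field from the results of \cite{P} and \cite{MP}.

\begin{theorem}\label{main}
For every algebraically closed field $\kk$,
\[
\partial\Te=\partial\T_3(\kk)=\T_2\setminus\{1\}.
\]
Moreover, for each $\eta>0$ only finitely many $c\in\Te$ satisfy
$\T_2\cap[c-\eta,c]=\varnothing$. In particular, $\Te$ satisfies the ACC.
\end{theorem}

One may ask whether the thresholds themselves depend on the
characteristic. For polynomials this question appears in
\cite[Definition~2]{Ko3}, and for ideals on smooth varieties of low
dimension it is studied by Ishii \cite{I}. We answer it for threefolds
with arbitrary log canonical singularities, outside two characteristics.

\begin{theorem}\label{same}
If $\kk$ is algebraically closed and $\operatorname{char}\kk\neq2,3$, then
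\[
\T_3(\kk)=\T_3(\CC).
\]
More generally, $c(X,F)\in\T_3(\CC)$ for every $X$ in the definition of
$\Te$ whose residue field is perfect of characteristic $\ne2,3$.
\end{theorem}

Thus every statement about the set $\T_3$ holds in characteristic
$p\ge5$. For example, the largest threshold below $1$ is $41/42$
\cite{Ko1}. We do not know whether Theorem~\ref{same} holds in
characteristics $2$ and $3$.

The proof of Theorem~\ref{main} follows the scheme of \cite{P},
\cite{MP} and \cite{HMX}. The first two of these use Alexeev's boundedness
theorem \cite{A}. Versions of it over imperfect fields are known
\cite{BM}, \cite{BD}, \cite{Bd}, but over arbitrary fields even regular
del Pezzo surfaces are unbounded (see \cite{Bd}). We bound numerical
invariants instead. For Theorem~\ref{same} we degenerate and lift log
surfaces. In characteristic $5$ some of them do not lift, and we compute
their thresholds from Nagaoka's list \cite{N}. Both proofs start from the
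following reduction, which over $\CC$ is contained in \cite{P} and
\cite[\S11]{HMX}.

\begin{proposition}\label{red}
Let $c=c(X,F)\in\Te$, and let $o$ be the closed point of $X$. Then either
\begin{enumerate}
\item[(i)] $c\in\T_2$; or
\item[(ii)] over the residue field of $o$ there is a projective klt log
surface $(S,\Theta)$ with $\rho(S)=1$, $K_S+\Theta\equiv0$ and
\[
\Theta=\sum\Bigl(1-\frac1{m_i}+\frac{k_ic}{m_i}\Bigr)D_i,\qquad
m_i\in\NN,\quad k_i\in\ZZ_{\ge0},\quad \sum k_i>0.
\]
\end{enumerate}
Conversely, if $c\in\T_2$, or if $c>0$ and a log surface as in {\rm(ii)}
exists over an algebraically closed field $\kk$, then $c\in\T_3(\kk)$.
\end{proposition}

\section{Preliminary results}
\subsection*{Notation}
Schemes are Noetherian and excellent and have dualizing complexes.
Divisors have rational coefficients. Our terminology is that of
\cite{Ko4}. We write $A(E,\Theta)$ for the log discrepancy of a prime
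divisor $E$ on or over $X$. A pair is \emph{$\epsilon$-lc} if all these
numbers are at least $\epsilon$. The normalization of $S$ is $S^\nu$.
Degrees and intersection numbers are taken over the ground field, which
is arbitrary unless stated otherwise. We use log resolutions in dimension
at most three \cite{CP}, \cite{KW} and the MMP for excellent surfaces
\cite{T1}. The next theorem extends a result of Hacon and Witaszek
\cite{HW}.

\begin{theorem}[{\cite[Theorem 9]{Ko5}, \cite{KW}}]\label{dlt}
Let $X$ be a normal local scheme of dimension at most three, and let
$\Theta$ be a boundary such that $K_X+\Theta$ is $\QQ$-Cartier. There is a
projective birational morphism $g\colon Y\to X$ whose exceptional locus is
a union of $\QQ$-Cartier prime divisors, with sum $E$, such that
$(Y,\Theta_Y+E)$ is dlt and $K_Y+\Theta_Y+E$ is $g$-nef. Here $\Theta_Y$
is the proper transform of $\Theta$.
\end{theorem}

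By the negativity lemma $K_Y+\Theta_Y+E\le g^*(K_X+\Theta)$, with equality
if $(X,\Theta)$ is lc.

\subsection{Adjunction}\label{adj}
Let $(X,S+\sum\vartheta_iD_i)$ be lc, with $S$ prime. Then $(S^\nu,\Diff)$
is lc. At a codimension one point of $S^\nu$, either the coefficient of
$\Diff$ is $1$ and no $D_i$ passes through the point, or the coefficient is
\begin{equation}\label{diff}
1-\frac1m+\sum\frac{r_i\vartheta_i}{m},\qquad m\in\NN,\ r_i\in\ZZ_{\ge0},
\end{equation}
where $r_i>0$ exactly when $D_i$ passes through it
\cite[3.45 and \S4.1]{Ko4}.

\begin{corollary}[{cf.\ \cite{HW}, \cite{Ko5}}]\label{inv}
Let $X$ be normal, local and three-dimensional, and let $S+\Theta$ be a
boundary with $S$ a normal prime divisor and $K_X+S+\Theta$
$\QQ$-Cartier. If $(S,\Diff_S(\Theta))$ is klt, then $(X,S+\Theta)$ is lc.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{dlt}. If $g$ is not an isomorphism, its closed fibre
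lies in $E$, so $E$ meets $S_Y$. As $E$ is $\QQ$-Cartier, the different on
$S_Y^\nu$ has a component with coefficient $1$. Its log discrepancy with
respect to $(S,\Diff_S(\Theta))$ is at most $0$, which is impossible.
\end{proof}

\subsection{}\label{std}
Call $(\Delta,F)$ a \emph{standard couple} if
\[
\Delta=\sum\Bigl(1-\frac1{m_i}\Bigr)D_i,\qquad F=\sum\frac{k_i}{m_i}D_i,
\]
where the $D_i$ are distinct prime divisors, $m_i\in\NN\cup\{\infty\}$ and
$k_i\in\ZZ_{\ge0}$. For $c>0$, a \emph{$c$-pair} is an lc pair
$(S,\Delta+cF)$, projective over a field, such that $(\Delta,F)$ is a
standard couple, $F\ne0$ and $K_S+\Delta+cF\equiv0$.

Standard couples are stable under adjunction: if $(X,S+\Delta+cF)$ is lc,
then $\Diff(\Delta+cF)=\Delta'+cF'$ for a standard couple $(\Delta',F')$.
Indeed, in \eqref{diff} either $\sum r_i(1-1/m_i)=1$ and $F$ misses the
point, or at most one $D_i$ with $m_i>1$ passes through it, and then
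$r_i=1$. In the second case the new index is $m$ or $mm_i$. Note that
$F'\neq0$ if $F$ is $\QQ$-Cartier and meets $S$.

\subsection{}\label{curves}
The set $\T_2$ contains $0$ and all $1/n$, is closed, and satisfies the
ACC. A number $c>0$ lies in $\T_2$ if and only if
\begin{equation}\label{T2}
\sum\Bigl(1-\frac1{m_i}+\frac{k_ic}{m_i}\Bigr)=2,\qquad
k_ic\le1,\quad\sum k_i>0
\end{equation}
for some $m_i\in\NN$, $k_i\in\ZZ_{\ge0}$ (see \cite{Ku},
\cite[Corollary 3.2]{P}). Hence \emph{if a one-dimensional $c$-pair exists
over any field, then $c\in\T_2$}. Indeed, the canonical class of the curve
has degree $-2$ over its field of constants. To get \eqref{T2}, count a
point of degree $n$ as $n$ points and write a coefficient with
$m_i=\infty$ as $\frac12+\frac12$.

\begin{lemma}\label{meet}
Let $(X\ni o,\Delta)$ be a local lc pair of dimension $2$ or $3$, and let
$F\ne0$ be an effective $\QQ$-Cartier divisor with threshold $c>0$ with
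respect to it. Suppose that every divisor computing $c$ has centre $o$.
Apply Theorem~\ref{dlt} to $\Delta+cF$. Then $F_Y$ is $\QQ$-Cartier and
meets a component of $E$ lying over $o$.
\end{lemma}
\begin{proof}
Write $g^*F=F_Y+G$. Since $G$ is $\QQ$-Cartier, so is $F_Y$. No component
of $F$ computes $c$, so $F_Y$ contains no lc centre of the dlt pair
$(Y,\Delta_Y+cF_Y+E)$. This pair therefore stays lc when $c$ is slightly
increased, and so $G\ne0$. Every component of $G$ computes $c$ and hence
lies over $o$. The connected set $g^{-1}(o)$ is covered by $F_Y$ and $G$
and meets both. Thus $F_Y$ meets $G$.
\end{proof}

\begin{corollary}\label{two}
Let $(\Delta,F)$ be a standard couple on a local scheme $X$ of dimension
at most two, with $(X,\Delta)$ lc and $F\neq0$ $\QQ$-Cartier. Then the
threshold $c$ of $F$ with respect to $(X,\Delta)$ lies in $\T_2$.
\end{corollary}
\begin{proof}
We may assume $c>0$. If a component of $F$ computes $c$, then $c=1/k_i$.
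Otherwise Lemma~\ref{meet} and \ref{std} give a one-dimensional $c$-pair.
\end{proof}

\begin{lemma}[{cf.\ \cite[\S6]{D}}]\label{near}
Let $I\subset[0,1]\cap\QQ$ be a DCC set containing $1$. There is
$\epsilon_0\in(0,1)$ such that the following hold for $1-\epsilon_0<t<1$.
\begin{enumerate}
\item[(i)] There is no relation
$\sum\bigl(1-\frac1{m_i}+\frac{f_i+k_it}{m_i}\bigr)=2$ with all terms at
most $1$, where $m_i\in\NN$, the $k_i\in\ZZ_{\ge0}$ are not all zero, and
the $f_i$ are (possibly empty) sums of elements of $I$.
\item[(ii)] Let $S$ be a $\QQ$-factorial surface, $\Theta$ a divisor with
coefficients in $I$, and $C\not\subset\Supp\Theta$ a prime divisor. If
$(S,\Theta+tC)$ is lc, then so is $(S,\Theta+C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose there are relations with $t=t_n$ increasing to $1$. Their
terms lie in a DCC set, and so do sums of their terms. For $n\gg0$, a term
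with $k_i>0$ has $k_i=1$ and $f_i=0$. The other terms then add up to
$1+(1-t_n)/m_i$, which tends to $1$ from above. This is a contradiction.

(ii) Otherwise the threshold of $C$ with respect to $(S,\Theta)$ lies in
$[t,1)$. Lemma~\ref{meet} and \ref{adj} then give a relation as in (i).
\end{proof}

\subsection{}\label{ray}
We recall the two-ray game. Let $(S,B)$ be a projective klt surface with
$\rho(S)=1$ and $K_S+B\equiv0$, and let $A(E,B)<1$. If $E$ is a curve on
$S$, put $W=S$. Otherwise extract $E$. As $-E$ is not nef, slightly lowering
the coefficient of $E$ shows that there is a contractible extremal ray
which is positive on $E$. If its contraction is birational, let $W$ be the
image. If it is a fibration, let $W$ be its total space.

Let $\ell$ be a fibre in the last case, and any curve on $W$ in the first
two cases, where $\rho(W)=1$. Then $W$ is $\QQ$-factorial, $\ell$ is nef
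and $E\cdot\ell>0$. Every numerically trivial log divisor on $S$ has a
crepant transform on $W$. If $(W,E+B')$ is lc and
$(K_W+E+B')\cdot\ell=0$, then the generic fibre, or $E^\nu$ when
$\rho(W)=1$, carries an lc log divisor of degree zero. We call this the
\emph{associated curve}. Every component of $B'$ that is positive on
$\ell$ contributes to its boundary.

\begin{lemma}\label{deg}
Let $Y$ be a regular projective surface with $-K_Y$ big. There is a
homomorphism $\deg\colon\Pic(Y)/{\equiv}\to\ZZ$ which is non-negative on
effective divisors and positive on big ones, with $\deg(-K_Y)\le3$.
\end{lemma}
\begin{proof}
Take $\kappa=H^0(\OOO_Y)$ as the ground field. Let $h\colon Y'\to Y$ be the
minimal resolution of the normalization of
$(Y_{\bar\kappa})_{\mathrm{red}}$. By \cite[Theorem 4.2]{T2} and
minimality, $h^*K_Y-K_{Y'}$ is equivalent to an effective divisor. So
$-K_{Y'}$ is big, and $Y'$ dominates $\PP^2$ or a ruled surface. Put
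$\deg L=h^*L\cdot\ell$, where $\ell$ is the pullback of a line or a fibre.
\end{proof}

\section{Proof of Proposition~\ref{red}. Corollaries}
Assume that $c\notin\T_2$. By Corollary~\ref{two}, applied to localizations
of $X$, every divisor computing $c$ has centre $o$. So Lemma~\ref{meet} and
\ref{std} give a two-dimensional $c$-pair over the residue field of $o$.

\subsection{}\label{rank}
Let $(S,\Theta=\Delta+cF)$ be any two-dimensional $c$-pair with
$c\notin\T_2$. Replace it by a $\QQ$-factorial dlt modification and run the
$(K_S+\Delta)$-MMP. Since $K_S+\Delta\equiv-cF$, each extremal ray is
positive on $F$. Hence $F$ remains non-zero, every model is a $c$-pair, and
we end with a Mori fibre space. By \ref{curves} its base is not a curve, so
the last model has $\rho=1$.

On no model does a component of $\down{\Theta}$ meet $F$. For if it lies in
$F$, then $c=1/k_i$, and otherwise adjunction gives a one-dimensional
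$c$-pair. So no such component is contracted, and none exists on the last
model. Therefore the dlt model was klt, and we obtain (ii).

\subsection{}
For the converse, let $(S,\Theta=\Delta+cF)$ be a klt $c$-pair over $\kk$
with $\rho(S)=1$ and $\dim S\le2$. Then $S$ is rational, and numerically
trivial divisors on it are $\QQ$-linearly trivial. Put
$H=\sum\frac1{m_i}D_i$ and form the Demazure cone
\[
X=\Spec\bigoplus_{n\ge0}H^0(S,\down{nH}),\qquad
\widetilde X=\Spec_S\bigoplus_{n\ge0}\OOO_S(\down{nH}).
\]
The morphism $\widetilde X\to X$ contracts the zero section $S_0$ of
$q\colon\widetilde X\to S$. The multiplicity of $q^*D_i$ is $m_i$, so
$q^*F$ is an integral divisor. Let $F_X$ be its image on $X$. We have
\[
S_0+q^*H\sim0,\qquad K_{\widetilde X}+S_0=q^*(K_S+\Delta).
\]
Hence $K_X$ and $F_X$ are $\QQ$-Cartier, and
$K_{\widetilde X}+S_0+cq^*F\qq0$ is the pullback of $K_X+cF_X$.

To see that this pair is lc, repeat the construction with the pullback of
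$H$ on a log resolution $Y$ of $(S,\Theta)$. Let $D$ be the reduced sum of
the exceptional curves and the transforms of the $D_i$. In any
characteristic we get a toroidal variety, proper and birational over
$\widetilde X$, whose toroidal log canonical divisor is the pullback of
$K_Y+D$. The crepant transform of $\Theta$ is at most $D$, so $(X,cF_X)$ is
lc. As $S_0$ is an lc place with centre in $F_X$, we get $c(X,F_X)=c$.

For $\dim S=2$ this is the assertion. If $c\in\T_2$ is not $0$ or $1/n$,
apply the construction to the pair on $\PP^1$ given by \eqref{T2} and
multiply by a line. The values $1/n$ come from multiple planes, and $0$
comes from the product of a cone over an elliptic curve with a line.
This proves Proposition~\ref{red}.

\begin{corollary}\label{crit}
If a two-dimensional $c$-pair exists over a perfect subfield of an
algebraically closed field $\kk$, then $c\in\T_3(\kk)$. If one exists over
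some field of characteristic zero, then $c\in\T_3(\kk)$ for every
algebraically closed $\kk$ of characteristic zero.
\end{corollary}
\begin{proof}
For the first statement, extend the field, take a component, and use
\ref{rank} and Proposition~\ref{red}. For the second, we may assume that
$c\notin\T_2$ and that the pair is klt with $\rho=1$. Spreading it out
together with a log resolution and specializing, we get a klt $c$-pair over
a number field.
\end{proof}

\begin{corollary}\label{easy}
$\T_2\setminus\{1\}\subset\partial\T_3(\kk)$ for every algebraically closed
$\kk$.
\end{corollary}
\begin{proof}
The case of $0$ is clear. For $0<\gamma<1$ in $\T_2$, choose a relation
\eqref{T2} with all $k_i\gamma<1$. (If $\gamma=1/N$, take $2N$ terms with
$m_i=k_i=1$.) Put $c=\gamma+(n\sum k_i/m_i)^{-1}$. Take general lines on
$\PP^2$ with coefficients $1-1/m_i+k_ic/m_i$, and one more line with
coefficient $1-1/n$. For $n\gg0$ this is a klt $c$-pair.
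\end{proof}

\section{Proof of the main theorem}
All constants in this section are independent of the ground field. We
first treat pairs with a small log discrepancy. The next proof adapts the
argument used in \cite{HMX} to bound volumes.

\begin{lemma}\label{gap}
For $I$ as in Lemma~\ref{near} there is $\epsilon_1>0$ with the following
property. Let $(S,\Theta+(1-a)C)$ be a projective klt surface with
$\rho(S)=1$ and $K_S+\Theta+(1-a)C\equiv0$, where $\Theta$ has
coefficients in $I$ and $C\not\subset\Supp\Theta$ is prime. Then
$a\ge\epsilon_1$.
\end{lemma}
\begin{proof}
Suppose that $a$ is small. By Lemma~\ref{near}, $(S,\Theta+C)$ is lc, and
\[
v:=\deg\bigl(K_{C^\nu}+\Diff(\Theta)\bigr)=aC^2>0.
\]
We claim that $C^\nu$ has a closed point of degree at most $Mv$, where $M$
depends only on $I$. Let $g$ be the genus of $C^\nu$ over its field of
constants, and let $d$ be the degree of that field. The coefficients of the
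different, and the number $v/d$, lie in DCC sets depending only on $I$. So
their positive values are bounded away from zero. If $g=0$, use a point of an
anticanonical divisor, which has degree at most $2d$. If $g=1$, use a point
of the different. If $g\geq2$, use a point of a canonical divisor. This
proves the claim.

Thus the minimal resolution $\pi\colon Y\to S$ has a closed point $P$ of
degree at most $MaC^2$. Put $\tau=3\sqrt{Ma}$, and assume that
$a+\tau<\epsilon_0$. By Riemann--Roch there is an effective $D\qq C$ with
$\mult_P\pi^*D>2/\tau$. Consider
\[
B_t=\Theta+(1-a-t)C+tD\equiv-K_S.
\]
The pair $(S,B_0)$ is klt. For $t\le\tau$ the crepant transform of $B_t$ on
$Y$ is at least $t\pi^*D$, so $(S,B_\tau)$ is not lc. Choose $t\in(0,\tau)$
maximal with $(S,B_t)$ lc, and let $E$ be an lc place. Since $\rho(S)=1$,
the coefficient of $C$ in $D$ is at most $1$. Hence $E\ne C$.

Apply \ref{ray} to $E$ and $B_{t'}$, with $t'$ slightly less than $t$. Let
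$\Theta'$, $C'$, $D'$ be the transforms on $W$, with $E$ omitted. Then
\begin{align*}
(K_W+E+\Theta'+(1-a)C')\cdot\ell&=A(E,B_0)\,E\cdot\ell>0,\\
(K_W+E+\Theta'+(1-a-t)C')\cdot\ell&=-tD'\cdot\ell\le0.
\end{align*}
So $C'\cdot\ell>0$, and $(K_W+E+\Theta'+sC')\cdot\ell=0$ for some
$s\in[1-a-t,1-a)$. The pair in the second line is lc. By
Lemma~\ref{near}(ii), so is $(W,E+\Theta'+sC')$. Its associated curve
contradicts Lemma~\ref{near}(i).
\end{proof}

\begin{lemma}\label{small}
For every $\eta>0$ there is $\epsilon>0$ such that, if a klt
two-dimensional $c$-pair with $\rho=1$ is not $\epsilon$-lc, then
$\T_2\cap[c-\eta,c]\neq\varnothing$.
\end{lemma}
\begin{proof}
Fix an integer $N>1/\eta$ and put $c_1=\down{Nc}/N$. As $0\in\T_2$, we may
assume that $c_1>0$. The set
\[
I=\Bigl\{1-\frac{j}{Nm}\ \Bigm|\ 0\le j\le N,\ m\in\NN\Bigr\}
\]
satisfies the DCC. Let $\epsilon=\min(\epsilon_0,\epsilon_1)$ for this $I$.
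Take a divisor $C$ of log discrepancy $a<\epsilon$ and apply \ref{ray}. We
get a klt pair with
\[
K_W+(1-a)C+\Delta'+cF'\equiv0,
\]
where $(\Delta',F')$ is a standard couple. The coefficients of
$\Delta'+c_1F'$ lie in $I$. By Lemma~\ref{near}(ii),
$(W,C+\Delta'+c_1F')$ is lc.

We claim that $(K_W+C+\Delta'+c_1F')\cdot\ell\le0$. Otherwise, for some
$a'\in(0,a]$, the klt log divisor $K_W+(1-a')C+\Delta'+c_1F'$ is trivial
on $\ell$. This contradicts Lemma~\ref{gap} if $\rho(W)=1$, and
Lemma~\ref{near}(i) on the generic fibre otherwise.

On the other hand, $(K_W+C+\Delta'+cF')\cdot\ell=aC\cdot\ell>0$. Hence
$F'\cdot\ell>0$, and $(K_W+C+\Delta'+\gamma F')\cdot\ell=0$ for some
$\gamma\in[c_1,c)$. If $(W,C+\Delta'+\gamma F')$ is lc, its associated curve
is a $\gamma$-pair, so $\gamma\in\T_2$. If not, the threshold of $F'$ with
respect to $(W,C+\Delta')$ lies in $[c_1,\gamma)$, and it belongs to $\T_2$
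by Corollary~\ref{two}.
\end{proof}

For $\epsilon$-lc pairs we count blowups, as in \cite{A} and \cite{AM}.
Over an arbitrary field the intersection numbers need not be bounded, so we
compare them with the least degree of a point that is blown up.

\begin{lemma}\label{pic}
Let $Y$ be a regular projective surface and let $B\ge0$ be a big divisor
such that $K_Y+B\equiv0$ and $(Y,B)$ is $\epsilon$-lc, where
$0<\epsilon\le1$. Then $\rho(Y)$ is bounded in terms of $\epsilon$.
\end{lemma}
\begin{proof}
For an integral curve $D$ put $d(D)=h^0(\OOO_{D^\nu})$. This number divides
the degree of every line bundle on $D$, and $(K+D)\cdot D\ge-2d(D)$. Let $D$
lie on a regular surface dominated by $Y$, and let $b$ be its coefficient in
the image of $B$. Then $(K+bD)\cdot D\le0$ and $b\le1-\epsilon$. Treating the
cases $D^2\geq0$ and $D^2<0$ separately, we get
\begin{equation}\label{neg}
-D^2\le\frac{2d(D)}\epsilon,\qquad K\cdot D+2d(D)\le\frac{2d(D)}\epsilon.
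\end{equation}
All these surfaces are of Fano type, so their extremal rays are spanned by
curves.

The $K_Y$-MMP writes $Y$ as the blowup of a regular Mori fibre space $Z$ at
closed points $P_1,\dots,P_r$, possibly infinitely near. We must bound $r$,
and we may assume that $r>0$. Let $\delta$ be the least degree of the
$P_j$. It is attained by a point $P\in Z$. Let $\sum b_iD_i$ be the image of
$B$ on $Z$.

\emph{Step 1: $K_Z^2\le21\delta$ and $\sum b_id(D_i)\le21\delta$.}

Suppose that $\rho(Z)=1$. Then
$\sum b_id(D_i)\le-K_Z\cdot\sum b_iD_i=K_Z^2$. Blow up $P$, with exceptional
curve $E$. The other extremal ray is spanned by an integral curve
$\Gamma\equiv-\lambda K_Z-\nu E$ with $\Gamma^2\le0$, and
$\lambda\ge\frac13$ by Lemma~\ref{deg}. Put $w=\sqrt{K_Z^2/\delta}$ and
$u=\lambda w$, so that $u\le\nu$. Since
$d(\Gamma)\le\Gamma\cdot E=\nu\delta$, adjunction on $\Gamma$ gives
\[
\lambda(\lambda-1)K_Z^2-\nu(\nu-1)\delta\ge-2\nu\delta,
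\quad\text{that is,}\quad u^2-uw\ge\nu(\nu-3).
\]
If $u\ge\frac32$, the right side is at least $u(u-3)$, so $w\le3$. Otherwise
$w=u/\lambda<\frac92$. In both cases $w^2\le21$.

Now suppose that $Z$ is fibred over a curve. Let $f$ be the scheme fibre
through $P$, and let $e\le\delta$ be the degree of its image point. Then
$-K_Z\cdot f=2e$. Let $\sigma$ be an integral curve spanning the other
extremal ray. We have $\sigma^2\le0$ and $d(\sigma)\le\sigma\cdot f=ne$ with
$n\in\NN$. Write $-K_Z\equiv x\sigma+yf$. Then $x=2/n$, and
\[
K_Z^2=-2xK_Z\cdot\sigma-x^2\sigma^2\le4xd(\sigma)+x(2-x)\sigma^2\le8e.
\]
The horizontal $D_i$ contribute at most $\sum b_iD_i\cdot f=2e$ to
$\sum b_id(D_i)$. Let the vertical part of $\sum b_iD_i$ be numerically
$\beta f$. Then
$\beta f\cdot\sigma\le-(K_Z+\sigma)\cdot\sigma\le2f\cdot\sigma$, so
$\beta\le2$. Hence the vertical $D_i$ contribute at most
$-K_Z\cdot\beta f\le4e$.

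\emph{Step 2.} Let $e_{ij}$ be the multiplicity at $P_j$ of the proper
transform of $D_i$, and put $\mu_j=\sum_ib_ie_{ij}$. Call $P_j$ \emph{heavy}
if $\mu_j\ge1-\epsilon/2$. The proper transforms on $Y$ satisfy
$D_i'\cdot D_l'\ge0$ for $i\ne l$, and $(K_Y+D_i')\cdot D_i'\ge-2d(D_i)$. Add
these inequalities with weights $b_ib_l$ and $b_i^2$. By \eqref{neg} and
Step~1,
\[
\sum_j\deg P_j\Bigl(\mu_j^2-\sum_ib_i^2e_{ij}\Bigr)\le
K_Z^2+\sum_ib_i^2\bigl(K_Z\cdot D_i+2d(D_i)\bigr)\le\frac{63\delta}\epsilon.
\]
Each bracket on the left is non-negative and is at least
$\mu_j(\mu_j-1+\epsilon)$. For a heavy point it is therefore at least
$\epsilon/4$. So there are at most $252/\epsilon^2$ heavy points.

\emph{Step 3.} The $P_j$ form a forest, in which the children of a point lie
on its first exceptional curve. All the exceptional curves have log
discrepancy in $[\epsilon,1]$. So a root has $1\le\mu_j\le2$ and is heavy.
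This bounds the number of roots.

Just after $P_j$ is blown up, write the boundary as $bE_j+B'$, where $E_j$ is
the new curve. Then $B'\cdot E_j=(1+b)\deg P_j$. At each child, $B'$ has
multiplicity at least $1-b\ge\epsilon$. So $P_j$ has at most $2/\epsilon$
children.

It remains to bound the length of a branch. Renumber it as $P_1,\dots,P_n$,
starting from the root, and put $a_j=A(E_j,B)$. For $j\ge2$ the point $P_j$
lies on $E_{j-1}$ and on at most one earlier $E_l$. Accordingly,
\[
a_j=a_{j-1}+1-\mu_j\qquad\text{or}\qquad a_j=a_{j-1}+a_l-\mu_j.
\]
By the proximity inequality $\mu_l\ge\sum_{P_j\in E_l}\mu_j$, the sum of the
$\mu_j$ over the points of the second kind is at most
$\sum_{l<n}(\mu_l-\mu_{l+1})\le2$. So at most $4/\epsilon$ of them have
$\mu_j>\epsilon/2$. Apart from these and the heavy points, every $P_j$
satisfies $a_j\ge a_{j-1}+\epsilon/2$. This can happen at most $2/\epsilon$
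times in a row, so $n$ is bounded.
\end{proof}

\begin{lemma}\label{num}
If $(S,\Delta+cF)$ is an $\epsilon$-lc two-dimensional $c$-pair with
$\rho(S)=1$, then the numerator of $c$ is bounded in terms of $\epsilon$.
\end{lemma}
\begin{proof}
Lemma~\ref{pic} applies to the minimal resolution $\pi\colon Y\to S$ with the
crepant boundary. Let $E_i$ be the exceptional curves. By \eqref{neg} and
Hadamard's inequality for definite matrices, the integer matrix
$\bigl(E_i\cdot E_j/d(E_i)\bigr)$ has determinant at most
$(2/\epsilon)^{\rho(Y)}$ in absolute value. This determinant clears the
denominators of the pullback of any Weil divisor. Also, $m_i\le1/\epsilon$.
So $N\pi^*(K_S+\Delta)$ and $N\pi^*F$ are integral for some $N$ depending
only on $\epsilon$. With the degree of Lemma~\ref{deg},
\[
c=\frac{\deg(-N\pi^*(K_S+\Delta))}{\deg(N\pi^*F)}.
\]
As $\pi^*(K_S+\Delta)\ge K_Y$, the numerator is at most $3N$.
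\end{proof}

\subsection{}
We can now prove Theorem~\ref{main}. Fix $\eta>0$, and let $c\in\Te$ satisfy
$\T_2\cap[c-\eta,c]=\varnothing$. Then $c>\eta$. The surface given by
Proposition~\ref{red} is $\epsilon$-lc by Lemma~\ref{small}, with $\epsilon$
depending only on $\eta$. By Lemma~\ref{num} there are only finitely many
such $c$.

Let distinct $c_n\in\Te$ converge to $\gamma$. By what we have just shown,
there are $\gamma_n\in\T_2$ with $\gamma_n\le c_n$ and $\gamma_n\to\gamma$.
Since $\T_2$ is closed, $\gamma\in\T_2$. Since $\T_2$ satisfies the ACC,
$c_n\ge\gamma_n\ge\gamma$ for $n\gg0$. Hence $\Te$ satisfies the ACC and
$\gamma\ne1$. Corollary~\ref{easy} gives the opposite inclusion.

\section{Proof of Theorem~\ref{same}}
Characteristic zero is covered by Proposition~\ref{red} and
Corollary~\ref{crit}. So let $\kk$ be algebraically closed of characteristic
$p\ge5$. As $\T_2$ lies in both $\T_3$ and $\T_3(\kk)$, we assume throughout
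that $c\notin\T_2$.

\subsection{Reduction modulo $p$}
Let $c\in\T_3$. As in Corollary~\ref{crit}, there is a klt $c$-pair
$(S,\Delta+cF)$ over a number field. Let $V$ be the spectrum of the local
ring of this field at a prime over $p$. Choose a regular projective model
$\mathcal Y\to V$ of a log resolution of $S$ on which the following divisors
have simple normal crossings: the reduced closed fibre $\mathcal Y_0$, the
closures $\mathcal E_j$ of the exceptional curves, and the closures
$\mathcal D$ and $\mathcal F$ of the transforms of $\Delta$ and $F$. Put
\[
L=K_{\mathcal Y}+\mathcal Y_0+\sum\mathcal E_j+\mathcal D+c\mathcal F.
\]
On the generic fibre, $L$ is equivalent to a combination of all the
exceptional curves with positive coefficients.

A pseudo-effective $\QQ$-factorial dlt log threefold, projective over $V$,
has an MMP that ends with a minimal model. This is proved in \cite{B+} for
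$p>5$ and in \cite{XX} for $p=5$. Run it for $L$. On the generic fibre it
contracts exactly the exceptional curves. So on the minimal model $L$ is nef,
and it is numerically trivial on the generic fibre $S$. Intersecting with an
ample divisor, we see that $L$ is numerically trivial on every component of
the closed fibre.

The $\QQ$-Cartier divisor $\mathcal F$ is horizontal and proper over $V$, so
it meets one of these components. By \ref{std}, the normalization of that
component is a $c$-pair over a finite field. By Corollary~\ref{crit},
$c\in\T_3(\kk)$.

\subsection{}
By Proposition~\ref{red}, extension of the perfect residue field, and
\ref{rank}, the rest of the theorem reduces to this claim: \emph{if
$(S,\Theta=\sum\vartheta_iD_i)$ is a two-dimensional klt $c$-pair over $\kk$
with $\rho(S)=1$, then $c\in\T_3$.}

Here $S$ is a klt del Pezzo surface. Let $\pi\colon Y\to S$ be its minimal
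resolution, with exceptional curves $E_j$. We say that $S$ \emph{lifts} if
$(Y,\sum E_j)$ is the closed fibre of a smooth projective scheme
$\mathcal Y$ over the Witt ring $W(\kk)$ with a relative simple normal
crossing divisor $\sum\mathcal E_j$. For $p>5$ this always holds, by
\cite[Theorem 7.2]{L} and \cite[Proposition 2.5]{ABL}.

\subsection{Case: $S$ lifts}
Since $Y$ is rational, $\Pic\mathcal Y\simeq\Pic Y$. Sections of a line
bundle on $Y$ with vanishing $H^1$ extend to $\mathcal Y$. Put
\[
L_i=K_Y+\up{\pi^*(D_i-K_S)}.
\]
As $S$ is klt, $L_i$ is the proper transform of $D_i$ plus an effective
exceptional divisor. We argue as in \cite{CTW}. Subtracting a small
exceptional divisor makes $\pi^*(D_i-K_S)$ ample without changing its
round-up. Hara's theorem \cite[Corollary 3.8]{H} gives
$H^1(Y,K_Y+\up{A})=0$ for $p>2$ and $A$ ample, provided that $Y$ lifts to
$W_2(\kk)$ together with a simple normal crossing divisor supporting the
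fractional part of $A$. So $H^1(Y,L_i)=0$, and $L_i$ lifts to an effective
divisor $\mathcal L_i$.

Take a sufficiently ample Cartier divisor $H$ on $S$, and let $\mathcal H$
lift $\pi^*H$. Since $S$ has rational singularities, $H^1(Y,n\pi^*H)=0$ for
all $n\ge0$. Therefore
\[
\mathcal S=\Proj\bigoplus_{n\geq0}H^0(\mathcal Y,n\mathcal H)
\]
is normal, flat and projective over $W(\kk)$, with closed fibre $S$. The
morphism $\mathcal Y\to\mathcal S$ extends $\pi$, contracts the
$\mathcal E_j$, and is an isomorphism near the smooth locus of $S$. The
pushforward $\mathcal D_i$ of $\mathcal L_i$ restricts to $D_i$ there. So the
$\mathcal D_i$ are distinct prime divisors.

For suitable $\beta_j\in\QQ$ we have
$K_Y+\sum\vartheta_iL_i+\sum\beta_jE_j\qq0$. This relation lifts to
$\mathcal Y$, and its pushforward is
$K_{\mathcal S}+\sum\vartheta_i\mathcal D_i\qq0$. The different on $S$ is
$\Theta$. By Corollary~\ref{inv}, the pair
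$(\mathcal S,S+\sum\vartheta_i\mathcal D_i)$ is lc at every closed point, and
hence everywhere. Its generic fibre is a $c$-pair in characteristic zero, so
$c\in\T_3$.

\subsection{Case: $S$ does not lift}
Now $p=5$, and the possible $S$ are classified in \cite[Theorem 1.2]{N}. They
are the five surfaces of \ref{five} and the series of \ref{series}. A
singular point is denoted by the negated self-intersections of its
exceptional curves, so that $[2^4]$ is the point $A_4$.

\subsubsection{Subcase: the five surfaces}\label{five}
Weil divisors on $S$ modulo numerical equivalence form a cyclic group. Let $H$
be its ample generator, and write $-K_S\equiv\iota H$ and $D_i\equiv n_iH$.
Then
\begin{equation}\label{index}
\sum n_i\vartheta_i=\iota.
\end{equation}
Let $\delta$ be the discriminant of the lattice spanned by the $E_j$, and let
$t$ be its index in its saturation. Since $\Pic Y$ is unimodular,
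$H^2=t^2/\delta$, so $\iota t=\sqrt{\delta K_S^2}$. The saturation has corank
one, so its discriminant group is cyclic. Hence $5\mid t$ whenever two
singular points have discriminant $5$. This gives the following table.
\[
\begin{array}{l|c|c|c}
\text{singularities}&K_S^2&\delta&\iota\\ \hline
2[2^4]+[3]&1/3&75&1\\
2[2^4]+[2,4]&1/7&175&1\\
2[3,2]+[3]+[2]+[2^4]&2/15&750&2\\
{}[4,2]+[3,2^5]+[3,2]+[2]&2/455&910&2\\
{}[2,4]+[2,3,2^2]+[3]+[2^4]&5/231&1155&5
\end{array}
\]
If $\iota\le2$, then \eqref{index} multiplied by $2/\iota$ is a relation
\eqref{T2}, contrary to $c\notin\T_2$.

The last surface contains a curve $\Gamma$ with $-K_S\cdot\Gamma=5/77$
\cite[Example 4.2]{N}, so $\Gamma\equiv15H$. Its singular points have
discriminants at most $11$. Hence $n_i/77=D_i\cdot\Gamma\ge1/11$ for
$D_i\neq\Gamma$, and all $n_i\ge7$. By \eqref{index}, at most one $m_i$
exceeds $1$.

If some $m_i>1$, then the numerator of $c$ is at most
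$5m_i-(m_i-1)n_i\le3$. So $c$ is the threshold of a Fermat polynomial in at
most three variables. Otherwise $c=5/N$ with $N\ge7$. The numbers
\[
\tfrac57=\tfrac12+\tfrac17+\tfrac1{14},\qquad
\tfrac58=\tfrac12+\tfrac18,\qquad\tfrac59=\tfrac12+\tfrac1{18}
\]
are thresholds of diagonal polynomials. For $N\ge10$ write
$N=3k_1+2k_2+6k$ with $k_1\le1$ and $k_2\le2$. Then \eqref{T2} holds with
$m_1=2$, $m_2=3$ and $k$ further terms equal to $c$. In all cases
$c\in\T_3$.

\subsubsection{Subcase: the series}\label{series}
In characteristic $5$ the Du Val del Pezzo surface of type $2[2^4]$ has a
cuspidal anticanonical curve \cite[\S2.3]{N}. Resolve the surface and blow up
the cusp three times. We get a surface $Y_1$ with a $(-1)$-curve $E$ meeting
three disjoint curves $\Gamma_2,\Gamma_3,\Gamma_5$, where $\Gamma_r^2=-r$.

Choose $r\in\{1,2,3,5\}$. If $r=1$, replace $Y_1$ by its blowup at a further
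point of $E$, with exceptional curve $\Gamma_1$. Let $\Gamma$ be the monomial
divisor at $E\cap\Gamma_r$ with coprime positive weights $q$ along $E$ and
$j\le r$ along $\Gamma_r$. We also allow $\Gamma=\Gamma_1$ if $r=1$, and
$\Gamma=E$ if $r>1$; then $(q,j)=(0,1)$ and $(1,0)$ respectively. Extract
$\Gamma$ by blowing up nodes. Then contract both chains $[2^4]$, and the
total transform of $E+\sum\Gamma_s$ except for $\Gamma$. This yields all the
entries of \cite[Table 1]{N} other than $[3]$ and $[2,4]$. By
\cite[Theorem 1.2]{N} these are the remaining surfaces $S$, and their only
modulus is the point $E\cap\Gamma_1$.

Contracting the chains $[2^4]$ and all the $\Gamma_s$ on $Y_1$, we get a
surface $S_1$ with $\rho(S_1)=1$. The image $\bar E$ of $E$ satisfies
$\bar E^2=1/30$ and $K_{S_1}\equiv-2\bar E$. Write the crepant transform of
$\Theta$ on $S_1$ as $(1-a)\bar E+\Theta'$. Here $0<a\le1$, because $E$ lies on
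the minimal resolution of $S$. So
\[
\Theta'\cdot\bar E=\frac{1+a}{30}\le\frac1{15}.
\]
Every curve other than $\bar E$ has intersection number at least $1/5$ with
$\bar E$. Hence the coefficients of $\Theta'$ are at most $1/3$, and all its
components have $m_i=1$. Its proper transform on $Y_1$ is thus $cG$ with $G$
integral. Put $g_s=G\cdot\Gamma_s$. Then
\begin{equation}\label{nc}
nc=1+a,\qquad\text{where}\quad
n=30\Bigl(G\cdot E+\sum_s\frac{g_s}s\Bigr)\in\NN.
\end{equation}

Adjunction on $\Gamma_r$ gives $rA(\Gamma_r,\Theta)=1+a-cg_r=c(n-g_r)$. Since
$30/r\equiv1\pmod r$ and $r$ divides $30/s$ for $s\ne r$, the number
$(n-g_r)/r$ is an integer. It is at least $G\cdot E$. Also,
$\mult_\Gamma G\le j\,(G\cdot E)$. Therefore
\[
A(\Gamma,\Theta)=qa+jA(\Gamma_r,\Theta)-c\mult_\Gamma G=qa+cM_0,\qquad
M_0\in\ZZ_{\ge0}.
\]
As $\Gamma$ is a curve on $S$, we also have $A(\Gamma,\Theta)=(1-kc)/m$ with
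$m\in\NN$ and $k\in\ZZ_{\ge0}$. So $mqa=1-Mc$, where $M=k+mM_0$. If $q=0$,
then $c=1/M$. If $q>0$, then \eqref{nc} becomes
\[
\Bigl(1-\frac1{mq}+\frac{Mc}{mq}\Bigr)+nc=2,
\]
which is a relation \eqref{T2}. In both cases $c\in\T_2$, so this subcase
gives no further thresholds. The proof of Theorem~\ref{same} is complete.

\end{document}
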